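# Unique Witnesses and the Polynomial Hierarchy

Claude

*Autonomous unpublished manuscript*

### An oracle with UP = NP and an infinite hierarchy, and the optimality of Valiant–Vazirani isolation

**Abstract.** We construct an oracle relative to which UP = NP and the polynomial hierarchy is infinite. This settles the relativized form of a long-standing question. Previously no oracle was known even with UP = NP and $\Sigma_2^p\ne\Pi_2^p$.

We also show, without oracles, that the hierarchy does collapse if the unique witness must be one of the original witnesses. Any polynomial-size procedure that isolates a satisfying assignment of an $n$-input circuit with probability $n^{-1+\varepsilon}$ implies NP ⊆ coNP/poly. For general procedures, a collapse was previously known only at success probability of order $1/\log n$. Under the nonuniform exponential time hypothesis, the Valiant–Vazirani probability $\Omega(1/n)$ cannot be improved even to $\omega(1/n)$.

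## 1. Introduction

### 1.1 Does UP = NP collapse the hierarchy?

UP is the class of languages accepted by nondeterministic polynomial-time machines with at most one accepting path on every input. Fortnow lists among his favorite open problems whether UP = NP implies that the polynomial hierarchy PH collapses, and notes that this is open even in relativized worlds [F03, F16].

The strongest previous oracle we know of has UP = NP ≠ coNP. It is recorded in [F03], which asks for one with UP = NP and $\Sigma_2^p\neq\Pi_2^p$. In June 2026, Carleton et al. [C+26, §6] reported that no oracle is known with UP = NP and PH infinite. They also reported as open a 1996 question of Sheu and Long [SL96]: can UP reach the high hierarchy in a world where PH is infinite?

**Theorem 1.** *There is an oracle $A$ such that $\mathrm{UP}^A=\mathrm{NP}^A$ and $\Sigma_k^{p,A}\neq\Pi_k^{p,A}$ for every $k\ge1$.*

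Thus no relativizing proof derives a collapse to any level from UP = NP. Relative to $A$, the class UP contains NP-complete sets, which are high. So Theorem 1 also answers the question of Sheu and Long.

### 1.2 Can Valiant–Vazirani isolation be improved?

The accepting path of a UP machine for SAT need not reveal a satisfying assignment. Hemaspaandra, Naik, Ogihara and Selman [HNOS96] showed that PH collapses if an NP machine can always single out one satisfying assignment. Valiant and Vazirani [VV86] single one out with probability $\Omega(1/n)$. Dell, Kabanets, van Melkebeek and Watanabe [DKMW13] asked whether this probability can be improved.

A *filter procedure* is a randomized, nonuniform, polynomial-size transformation. Given a circuit $C(z)$ with $n$ inputs and description length $L$, and coins $\rho$, it outputs a circuit $D(z,u)$. Its set of *survivors* is
$$S(C,\rho)=\{z:\ C(z)=1\text{ and }\exists u\ D(z,u)=1\}.$$
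Its *success probability* on $C$ is $\Pr_\rho[|S(C,\rho)|=1]$.

A *pruning procedure*, the model of [DKMW13], is the special case with no auxiliary inputs $u$. Filter procedures also cover reductions $C\mapsto C'$ to unique satisfiability that have an efficient witness decoder $\mathrm{Dec}$. For these, take $D(z,u)=C'(u)\wedge[\mathrm{Dec}(u)=z]$.

The best previous results were the following.

- Black-box procedures have success $O(1/n)$, and general pruning with success $2/3+1/\mathrm{poly}(L)$ implies NP ⊆ P/poly [DKMW13].
- Ben Daniel lowered the latter threshold to $10/\log L$, even for inputs whose solution set is an affine subspace [BD26b]. The range between $1/n$ and $1/\log n$ was left open.
- If the output must be an explicit system of linear equations, success $n^{-1+\varepsilon}$ on affine inputs implies NP ⊆ P/poly. In that model, success $\omega(\log n/n)$ gives subexponential circuits for satisfiability [BD26c]. Arbitrary output circuits were left open.

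**Theorem 2.** *For every fixed $0<\varepsilon<1$, the following are equivalent.*

1. *NP ⊆ coNP/poly.*
2. *Some filter procedure has success $1$ on every satisfiable circuit.*
3. *Some filter procedure has success at least $n^{-1+\varepsilon}$ on every satisfiable circuit with $n$ sufficiently large.*
4. *Some filter procedure has success at least $L^{-1+\varepsilon}$ on every circuit with $n$ sufficiently large whose solution set is a nonempty affine subspace of $\mathbb F_2^n$.*

Statement 1 collapses PH [Y83]. Hence the Valiant–Vazirani exponent is optimal for arbitrary procedures unless PH collapses. A stronger hardness assumption gives the exact order.

**Theorem 3.** *Suppose a pruning procedure has success at least $p(n)$ on every satisfiable $n$-input circuit, where $np(n)\to\infty$. Then, for every $\delta>0$, satisfiability of $v$-input circuits of length $s$ has circuits of size $2^{\delta v}\mathrm{poly}(s)$. In particular, the nonuniform exponential time hypothesis fails.*

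### 1.3 Where the ideas come from

Both parts start from Ben Daniel's paper on membership comparability [BD26a], which considers neither question.

Section 11 of that paper builds an oracle from *layered random tables*. Each layer is a raw random table, corrected according to the NP-complete set defined by the lower layers. Nondeterminism can find rare certificates in the corrected table. The analysis replaces corrected tables by raw ones, using the fact that a fast randomized machine rarely queries an entry where they differ. Self-referential layering itself goes back to [BGS75].

We use this design with one random certificate for each satisfiable circuit. The replacement step needs a new argument, because an alternating machine can search the entire table. Our main lemma shows that a polynomial-time machine with an NP oracle for the raw table can *exactly simulate* NP queries to the corrected table. The simulation repeatedly finds and checks a candidate computation, as in Blum and Impagliazzo [BI87]. We bound the number of repetitions by an encoding argument in the style of Razborov's proof of the switching lemma [R95].

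Theorem 2 uses the other main idea of [BD26a], from its §13. A small statistical advantage need not be efficiently observable, as long as it can be *certified* by listing polynomially many occurrences. The isolation barriers above need tests that can be evaluated efficiently, which restricts either the number of solutions or the form of the output. Occurrence certificates remove both restrictions.

## 2. Conventions

Logarithms are base two. We use a standard encoding of circuits, possibly with oracle gates. A description of length $s$ has at most $s$ inputs, at most $s$ gates and at most $s$ wires. Descriptions can be efficiently padded to any greater length.

Let $\mathrm{SAT}^X$ be the set of descriptions of oracle circuits that are satisfiable with oracle $X$. We use two standard facts.

- **Locality.** Whether $C\in\mathrm{SAT}^X$ depends only on the strings of $X$ of length at most $|C|$.
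- **Completeness.** For each nondeterministic polynomial-time oracle machine, one oracle-free polynomial-time map reduces its language to $\mathrm{SAT}^X$, simultaneously for all $X$.

## 3. The oracle

Let $m_0=4$ and $m_{j+1}=m_j^2$. Make the following choices independently.

- Put each string of odd length into a set $B$ with probability $1/2$.
- For every $j$ and every $x\in\{0,1\}^{m_j}$, choose $w_x\in\{0,1\}^{3m_j}$ uniformly.

The *raw table* of layer $j$ is
$$G_j=\{xw_x:\ x\in\{0,1\}^{m_j}\}\subseteq\{0,1\}^{4m_j}.$$
Define the *corrected tables* $T_j$ inductively by
$$Y_j=\mathrm{SAT}^{B\cup T_0\cup\dots\cup T_{j-1}}\cap\{0,1\}^{m_j},\qquad T_j=\{xw_x:\ x\in Y_j\}.$$
The oracle is
$$A=B\cup\bigcup_{j\ge0}T_j .$$
Strings in layers $j,j+1,\dots$ are longer than $m_j$. By locality,
$$Y_j=\mathrm{SAT}^A\cap\{0,1\}^{m_j}.\tag{1}$$

**Lemma 4.** *For every outcome of the random choices, $\mathrm{UP}^A=\mathrm{NP}^A$.*

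*Proof.* Given an input to an $\mathrm{NP}^A$ language, compute an equivalent instance $C$ of $\mathrm{SAT}^A$. Take the least $j$ with $m_j\ge|C|$, so that $m_j\le\max(4,|C|^2)$. Pad $C$ to a description $x$ of length $m_j$. Guess $v\in\{0,1\}^{3m_j}$ and accept if $xv\in A$. By (1), there is exactly one accepting path if $C$ is satisfiable, and none otherwise. ∎

It remains to show that $\mathrm{PH}^A$ is infinite with probability one.

## 4. Removing one layer

Throughout this section, fix $m\ge2$ and an oracle $O$ with no strings of length $4m$. Let $Y=\mathrm{SAT}^O\cap\{0,1\}^m$. For a family $w=(w_x)_{x\in\{0,1\}^m}$ of $3m$-bit strings, put
$$G=\{xw_x:\ x\in\{0,1\}^m\},\qquad T=\{xw_x:\ x\in Y\}.$$
Note that $Y$ does not depend on $w$. We give an algorithm that decides $\mathrm{SAT}^{O\cup T}$ using the oracle $\mathrm{SAT}^{O\cup G}$.

By locality, for $|x|=m$ and $|v|=3m$,
$$xv\in T\iff xv\in O\cup G\ \text{ and }\ x\in\mathrm{SAT}^{O\cup G}.\tag{2}$$
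So membership in $T$ is an $\mathrm{NP}^{O\cup G}$ predicate. The difficulty lies in the negative answers.

### 4.1 Transcripts

Let $C$ be an oracle circuit of length $s$. Call its oracle gates of fan-in $4m$ *table gates*. A *transcript* $\pi$ consists of an input to $C$ and an answer bit for each table gate. Transcripts are strings of one fixed length, at most $2s$, and we order them lexicographically.

Evaluate $C$ on the input in $\pi$, using the listed answers at table gates and $O$ at all other oracle gates. This determines the string queried at each table gate. Let $\mathrm{Pos}(\pi)$ be the set of strings queried at table gates with answer 1. Let $\mathrm{Neg}(\pi)$ be the corresponding set for answer 0. Call $\pi$ *accepting* if the output is 1. None of these notions depends on $w$.

By induction along the gates, $C\in\mathrm{SAT}^{O\cup T}$ if and only if some accepting transcript satisfies
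$$\mathrm{Pos}(\pi)\subseteq T\quad\text{and}\quad\mathrm{Neg}(\pi)\cap T=\varnothing.\tag{3}$$

For $F,U\subseteq\{0,1\}^{4m}$, call $\pi$ *$(F,U)$-admissible* if it is accepting and
$$\mathrm{Pos}(\pi)\subseteq U,\qquad \mathrm{Neg}(\pi)\cap\bigl(F\cup\mathrm{Pos}(\pi)\bigr)=\varnothing .$$

### 4.2 The algorithm

**Algorithm Remove$(m,C)$.** Set $F_1=\varnothing$. In round $i=1,2,\dots$, do the following.

1. Find the first $(F_i,T)$-admissible transcript $\pi_i$. If there is none, reject.
2. If $\mathrm{Neg}(\pi_i)\cap T=\varnothing$, accept.
3. Otherwise the round *fails*. Set
$$F_{i+1}=F_i\cup\Bigl(\bigl(\mathrm{Pos}(\pi_i)\cup\mathrm{Neg}(\pi_i)\bigr)\cap T\Bigr).$$

**Lemma 5.** *For every $w$, Remove decides whether $C\in\mathrm{SAT}^{O\cup T}$ and has at most $2^m$ failed rounds. With oracle $\mathrm{SAT}^{O\cup G}$, round $i$ takes time polynomial in $m+s+i$. The program and the polynomial do not depend on $O$ or $w$.*

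*Proof.* We always have $F_i\subseteq T$. Hence an accepting transcript satisfying (3) is admissible in every round, and rejection is correct. If the algorithm accepts, then $\pi_i$ satisfies (3).

In a failed round, the nonempty set $\mathrm{Neg}(\pi_i)\cap T$ is disjoint from $F_i$ and contained in $F_{i+1}$. So there are at most $|T|\le2^m$ failed rounds.

We have $|F_i|\le si$. By (2), the existence of an $(F_i,T)$-admissible transcript with a given prefix is an $\mathrm{NP}^{O\cup G}$ predicate of $1^m$, $C$, the list $F_i$ and the prefix. Step 1 is therefore a prefix search. Steps 2 and 3 use (2) on at most $s$ strings. ∎

### 4.3 Few rounds fail

**Lemma 6 (main lemma).** *Fix $C$ of length $s$ and an integer $r\ge1$. For uniformly random $w$,*
$$\Pr[\text{Remove}(m,C)\text{ has at least }r\text{ failed rounds}]\le\bigl(s\,2^{-2m}\bigr)^r .$$

*Proof.* By Lemma 5 we may assume $r\le2^m$. Consider a $w$ for which the first $r$ rounds fail. For $i\le r$, let $g_i$ be the first table gate at which $\pi_i$ answers 0 to a member of $T$. Write that member as $q_i=x_iw_{x_i}$.

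Admissibility and step 3 give
$$q_i\notin F_i,\qquad q_i\notin\mathrm{Pos}(\pi_i),\qquad q_i\in F_{i+1}.\tag{4}$$
The sets $F_i$ increase, so the $q_i$ are distinct. Hence the $x_i$ are distinct. Moreover,
$$q_h\notin\mathrm{Pos}(\pi_i)\cup\mathrm{Neg}(\pi_i)\qquad\text{for }i<h\le r.\tag{5}$$
Otherwise step 3 would put $q_h$ into $F_{i+1}\subseteq F_h$, contradicting (4).

Let $U_i=T\setminus\{q_i,\dots,q_r\}$ for $i\le r$, and let $U_{r+1}=T$. By (4) and (5), $\mathrm{Pos}(\pi_i)\subseteq U_i$, so $\pi_i$ is $(F_i,U_i)$-admissible. Since $U_i\subseteq T$, every $(F_i,U_i)$-admissible transcript is also $(F_i,T)$-admissible. Therefore
$$\pi_i\text{ is the first }(F_i,U_i)\text{-admissible transcript.}\tag{6}$$
By (5) we also have
$$F_{i+1}=F_i\cup\Bigl(\bigl(\mathrm{Pos}(\pi_i)\cup\mathrm{Neg}(\pi_i)\bigr)\cap U_{i+1}\Bigr).\tag{7}$$

Encode $w$ by the list $(x_1,g_1),\dots,(x_r,g_r)$ together with the values $w_x$ for all $x\notin\{x_1,\dots,x_r\}$.

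We claim that this code determines $w$. The objects $O$, $Y$ and $C$ are fixed, and decoding need not be efficient. We know $F_1=\varnothing$, and the code gives
$$U_1=\{xw_x:\ x\in Y\setminus\{x_1,\dots,x_r\}\}.$$
Suppose $F_i$ and $U_i$ are known. Then (6) determines $\pi_i$. The string that $\pi_i$ queries at gate $g_i$ is $q_i$, which reveals $w_{x_i}$. This gives $U_{i+1}=U_i\cup\{q_i\}$, and (7) gives $F_{i+1}$. After $r$ steps all of $w$ is known.

There are at most $(2^ms)^r\,2^{3m(2^m-r)}$ codes and exactly $2^{3m2^m}$ families $w$. The ratio is $(s2^{-2m})^r$. ∎

Call $w$ *good for $O$* if, for every circuit $C$, Remove$(m,C)$ has fewer than $|C|$ failed rounds.

**Corollary 7.** *A uniform $w$ is good for $O$ with probability at least $1-2^{2-m}$.*

*Proof.* Circuits of length $s>2^m$ meet the requirement by Lemma 5. For $s\le2^m$, Lemma 6 with $r=s$ bounds the failure probability for one circuit by $2^{-ms}$. Finally, $\sum_{s\ge1}2^s2^{-ms}\le2^{2-m}$. ∎

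## 5. Removing all layers

Define hybrid oracles
$$A_j=B\cup\bigcup_{i<j}T_i\cup\bigcup_{i\ge j}G_i .$$
In particular $A_0=B\cup\bigcup_iG_i$, and the tables in $A_0$ are independent of $B$.

**Proposition 8.** *With probability one, $\mathrm{SAT}^A$ is decided by a deterministic machine with oracle $\mathrm{SAT}^{A_0}$ in time $2^{(\log s)^{O(1)}}$ on inputs of length $s$.*

*Proof.* Let $O_j=A_j\setminus G_j$. This oracle has no strings of length $4m_j$, and
$$A_j=O_j\cup G_j,\qquad A_{j+1}=O_j\cup T_j,\qquad Y_j=\mathrm{SAT}^{O_j}\cap\{0,1\}^{m_j}.$$
The last identity follows from locality.

The oracle $O_j$ is independent of the strings $w_x$ of layer $j$. Indeed, its lower layers depend only on $B$ and the choices below layer $j$, and its higher layers are raw. Condition on $O_j$ and apply Corollary 7. Layer $j$ is good for $O_j$ except with probability at most $2^{2-m_j}$. By the Borel–Cantelli lemma, with probability one only finitely many layers are not good. Fix such an outcome.

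On the exceptional layers, Lemma 5 bounds the number of failed rounds by a constant. Hence there is a constant $c\ge2$ such that the following holds for every $j$ and every $C$.

- If $|C|\ge4m_j$, then Remove$(m_j,C)$ decides whether $C\in\mathrm{SAT}^{A_{j+1}}$ within $|C|^c$ steps, using oracle $\mathrm{SAT}^{A_j}$.
- If $|C|<4m_j$, then $C\in\mathrm{SAT}^{A_{j+1}}$ if and only if $C\in\mathrm{SAT}^{A_j}$. So the query can be passed on unchanged.

Now let $C$ have length $s\ge4$. Take the least $\ell$ with $m_\ell\ge s$. Since $m_j=2^{2^{j+1}}$, we have $\ell\le\log\log s$. By locality, $C\in\mathrm{SAT}^A$ if and only if $C\in\mathrm{SAT}^{A_\ell}$.

Apply the reductions above recursively, for $j=\ell-1,\dots,0$. Queries at recursion depth $i$ have length at most $s^{c^i}$. Each causes at most $s^{c^{i+1}}$ further queries. The total time is therefore $s^{O(c^{\ell})}$. Since $c^\ell\le(\log s)^{\log c}$, this is $2^{(\log s)^{O(1)}}$. ∎

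## 6. The hierarchy is infinite

For a vector $f=(f_1,\dots,f_d)$ of positive integers, let $\Phi_f$ be the following read-once monotone formula. It has $d$ alternating layers of AND and OR gates, with AND gates at the bottom. Every gate in layer $i$ has fan-in $f_i$. It has $N(f)=\prod_if_i$ variables.

We use the average-case depth hierarchy theorem of Rossman, Servedio and Tan, in a weakened form.

**Theorem [RST15, Theorem 1].** *For every fixed $d\ge3$ there are $\delta>0$ and an infinite set $\mathcal F_d$ of vectors $f=(f_1,\dots,f_d)$ with the following property. For $f\in\mathcal F_d$, every unbounded-fan-in AND/OR circuit over literals, of depth at most $d-1$ and size at most $2^{N(f)^\delta}$, agrees with $\Phi_f$ on at most $3/4$ of all inputs.*

What remains is the standard passage from circuit lower bounds to random oracles [FSS84, BG81].

**Proof of Theorem 1.** Fix $k\ge1$ and put $d=k+5$. Let $V_f$ consist of the first $N(f)$ strings of length $2\lceil\log N(f)\rceil+1$. Identify these strings, in order, with the variables of $\Phi_f$. With $f$ written in binary, define
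$$\mathcal L_d(B)=\{f=(f_1,\dots,f_d):\ \Phi_f\text{ is true on the membership bits of }B\text{ at }V_f\}.$$
The input length is $|f|=O(1+\log N(f))$. One quantifier per layer selects a leaf, and $A$ agrees with $B$ on odd lengths. Hence $\mathcal L_d(B)\in\mathrm{PH}^A$. We show that $\mathcal L_d(B)\notin\Sigma_k^{p,A}$ with probability one.

Suppose that $\mathcal L_d(B)\in\Sigma_k^{p,A}$ and that the conclusion of Proposition 8 holds. A query to $A$ is a special case of a query to $\mathrm{SAT}^A$, so Proposition 8 can answer it. Consequently there are a deterministic oracle machine $M$, an integer polynomial $p$ and an integer $e$ such that, for all $f$,
$$f\in\mathcal L_d(B)\iff\exists y_1\forall y_2\cdots Qy_k\quad M^{\mathrm{SAT}^{A_0}}(f,y_1,\dots,y_k)=1.\tag{8}$$
Here $M$ is cut off after $t=2^{\lceil\log(|f|+2)\rceil^e}$ steps on every oracle, and $|y_i|=p(|f|)\le t$.

There are countably many triples $(M,p,e)$. So it suffices to fix one triple, fix all the strings $w_x$, and prove that (8) holds for all $f$ with probability zero over $B$.

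*The right side of (8) is a small circuit in the bits of $B$.* The raw tables are now constants. For $|C|\le t$, the statement $C\in\mathrm{SAT}^{A_0}$ is a DNF in the bits of $B$ with at most $2^{2t}$ terms. Indeed, there is at most one term for each input to $C$ and each sequence of oracle answers. Its negation is a CNF of the same size.

For fixed $f,y_1,\dots,y_k$, acceptance by $M$ is an OR, over at most $2^t$ answer sequences, of an AND of at most $t$ such DNFs and CNFs. This has depth at most 4. The quantifiers add $k$ layers. So the right side of (8) is computed by a circuit $E_f$ of depth at most $d-1$ and size $2^{O(t)}$. Since
$$t=2^{(\log\log N(f))^{O(1)}}=N(f)^{o(1)},$$
this size is at most $2^{N(f)^\delta}$ once $N(f)$ is large.

*Agreement on all inputs has probability zero.* Let $\mathcal E_f$ be the event that (8) holds at $f$. It depends on finitely many bits of $B$. Fixing the bits outside $V_f$ increases neither the size nor the depth of $E_f$. Hence, for large $f\in\mathcal F_d$, the event $\mathcal E_f$ has probability at most $3/4$ conditional on any setting of those bits.

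Choose large $f^{(1)},f^{(2)},\dots\in\mathcal F_d$ so that $V_{f^{(i)}}$ avoids all bits on which the earlier events depend. The first $i$ events then hold together with probability at most $(3/4)^i$, which tends to zero.

Thus, with probability one, $\mathrm{PH}^A\ne\Sigma_k^{p,A}$ for every $k$. Since $\Sigma_k^{p,A}=\Pi_k^{p,A}$ would imply $\mathrm{PH}^A=\Sigma_k^{p,A}$, Lemma 4 completes the proof. ∎

## 7. Optimality of Valiant–Vazirani isolation

This section uses no oracles and is independent of Sections 3–6.

### 7.1 Two standard tools

The first tool is the usual minimax-and-sampling argument. Compare [BD26a, Proposition 10.1] and [D15].

**Lemma 9.** *Let $\mathcal Y,\mathcal N\subseteq\{0,1\}^s$ be nonempty and disjoint. Let $\mathcal T$ be a finite set of Boolean functions on $\{0,1\}^s$, called tests, and let $\gamma>0$. Suppose that for all distributions $\mu$ on $\mathcal Y$ and $\nu$ on $\mathcal N$, some $\theta\in\mathcal T$ satisfies*
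$$\mathbb E_\nu\theta-\mathbb E_\mu\theta\ge\gamma .$$
*Then there are a list of $J=\lceil2(s+1)/\gamma^2\rceil$ tests and an integer $R$ such that every member of $\mathcal N$ passes at least $R$ of the listed tests, and every member of $\mathcal Y$ passes fewer than $R$.*

*Proof.* Consider the zero-sum game in which one player picks $\theta$, the other picks $(\varphi,\psi)\in\mathcal Y\times\mathcal N$, and the payoff is $\theta(\psi)-\theta(\varphi)$. The payoff against a mixed strategy of the second player depends only on its two marginals. By the minimax theorem, some distribution on tests satisfies
$$\min_{\psi\in\mathcal N}\Pr_\theta[\theta(\psi)=1]-\max_{\varphi\in\mathcal Y}\Pr_\theta[\theta(\varphi)=1]\ge\gamma .$$
Let $\beta$ be the midpoint of this minimum and maximum. Sample $J$ tests independently. By Hoeffding's inequality, the empirical pass rate of a fixed string fails to lie strictly on the correct side of $\beta$ with probability at most $e^{-J\gamma^2/2}<2^{-s}$. Take a union bound and set $R=\lceil\beta J\rceil$. ∎

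**Lemma 10 ([VV86]; see [DKMW13]).** *There are polynomial-size circuits that map each circuit $\psi$ of length $\ell$ to a list of circuits on the same inputs, all of one length $s=\mathrm{poly}(\ell)$, with two properties. If $\psi$ is unsatisfiable, so is every entry. If $\psi$ is satisfiable, some entry is uniquely satisfiable.*

*Proof.* One Valiant–Vazirani trial preserves unsatisfiability and isolates with probability $\Omega(1/\ell)$. Repeat it $O(\ell^2)$ times, fix the coins by a union bound over all $\psi$, and pad the outputs. ∎

### 7.2 Proof of Theorem 2

**(1) ⇒ (2).** The predicate "no $z'<z$ satisfies $C$" is in coNP. By (1) it has polynomial-size nondeterministic circuits. Hardwire $C$ into such a circuit and output it as $D(z,u)$. Only the first satisfying assignment survives.

**(2) ⇒ (3) ⇒ (4).** These are immediate, since $n\le L$.

**(4) ⇒ (1).** Fix a large $s$. Let $\mathcal Y$ and $\mathcal N$ be the sets of length-$s$ descriptions of uniquely satisfiable and unsatisfiable circuits, respectively. Regard each as a circuit on exactly $s$ inputs by requiring surplus inputs to be zero. Put $k=s^{\lceil1/\varepsilon\rceil}$.

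*The gadget.* We use a $k$-fold product of the two-instance gadget of [HNOS96, DKMW13]. For an array $\tau=(\varphi_{i,b})_{1\le i\le k,\ b\in\{0,1\}}$ of length-$s$ circuits, define
$$C_\tau(b_1,z_1,\dots,b_k,z_k)=\bigwedge_{i=1}^k\varphi_{i,b_i}(z_i).$$
This circuit has $k(s+1)$ inputs and length $L=O(ks\log(ks))$.

Suppose all entries lie in $\mathcal Y\cup\mathcal N$ and each pair $(\varphi_{i,0},\varphi_{i,1})$ contains a member of $\mathcal Y$. Then the solution set is a product of sets of size one or two. So it is a nonempty affine subspace over $\mathbb F_2$. Since $k^\varepsilon\ge s$,
$$kL^{-1+\varepsilon}=\Omega\!\left(\frac{k^\varepsilon}{(s\log(ks))^{1-\varepsilon}}\right)\longrightarrow\infty .$$
For large $s$, the procedure therefore has success at least $4/k$ on every such $C_\tau$.

*The tests.* A test $\theta$ specifies a position $(t,b)$, the other $2k-1$ entries of an array, and a coin string $\rho$ long enough for every $C_\tau$. On input $\varphi$, it inserts $\varphi$ at position $(t,b)$ to obtain $\tau$. It accepts if
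$$S(C_\tau,\rho)\text{ contains an assignment with }b_t=1-b .$$
Each test has a nondeterministic circuit of size $\mathrm{poly}(s)$. This circuit computes the output $D$ of the procedure. It then guesses the surviving assignment and the auxiliary input $u$, and checks them.

*The advantage.* Fix distributions $\mu$ on $\mathcal Y$ and $\nu$ on $\mathcal N$. A *full* pair consists of two independent samples from $\mu$. A *mixed* pair consists of independent samples from $\mu$ and $\nu$, in uniformly random order.

For $0\le t\le k$, let $H_t$ be the distribution of arrays with independent pairs, of which the first $t$ are full and the rest are mixed. Put
$$a_t=\Pr_{\tau\sim H_t,\ \rho}[S(C_\tau,\rho)\ne\varnothing].$$

For $1\le t\le k$, draw a test as follows. Choose $b$ and $\rho$ uniformly. Make the pairs before $t$ full and the pairs after $t$ mixed. Draw the entry at $(t,1-b)$ from $\mu$. Apply the test to an independent input $\varphi$.

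- If $\varphi\sim\nu$, then $\tau\sim H_{t-1}$. Since $\varphi$ is unsatisfiable, every solution has $b_t=1-b$. The test accepts with probability exactly $a_{t-1}$.
- If $\varphi\sim\mu$, then $\tau\sim H_t$, and $b$ is independent of $(\tau,\rho)$. The test rejects when there is no survivor. When there is exactly one survivor, it rejects with conditional probability $1/2$. So it accepts with probability at most $a_t-2/k$.

The difference between these acceptance probabilities, averaged over $t$, is at least
$$\frac1k\sum_{t=1}^k\Bigl(a_{t-1}-a_t+\frac2k\Bigr)=\frac{a_0-a_k+2}{k}\ge\frac1k .$$
Hence some fixed test satisfies $\mathbb E_\nu\theta-\mathbb E_\mu\theta\ge1/k$.

*The certificate.* Apply Lemma 9 with $\gamma=1/k$, and take the resulting list and threshold $R$ as advice. A certificate for $\varphi$ consists of $R$ distinct list positions, with a witness that $\varphi$ passes the test at each. Every member of $\mathcal N$ has a certificate, and no member of $\mathcal Y$ has one. The advice, the certificate and the verification all have polynomial size.

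Finally, apply Lemma 10 to an arbitrary circuit $\psi$. If $\psi$ is unsatisfiable, every entry of its list has a certificate. If $\psi$ is satisfiable, some entry lies in $\mathcal Y$ and has none. Thus unsatisfiability is in NP/poly, which proves (1). ∎

### 7.3 Proof of Theorem 3

Fix $\eta>0$. Circuits with boundedly many inputs can be handled by exhaustive search, so assume $v$ is large. Let $\mathcal Y$ and $\mathcal N$ be the uniquely satisfiable and the unsatisfiable $v$-input circuits of length $s$. We construct a deterministic circuit separating them, and may assume both are nonempty.

Put $h=\lceil\eta v\rceil$ and $K=2^h$. For $\tau=(\varphi_1,\dots,\varphi_K)$, define
$$C_\tau(i,z)=\varphi_i(z),$$
where the index $i$ is encoded by $h$ bits. This circuit has $n=v+h\le(1+1/\eta)h$ inputs. Write $p=p(n)$. Since $np(n)\to\infty$, we have $p\ln K\ge2$ for large $v$.

Fix $\mu$ on $\mathcal Y$ and $\nu$ on $\mathcal N$. For $0\le t\le K$, let $H_t$ fill a uniformly random set of $t$ positions from $\mu$ and all other positions from $\nu$, independently. Let $a_t$ be the probability of at least one survivor under $H_t$.

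For $1\le t\le K$, draw a test as follows. Choose a uniform set $I$ of $t-1$ positions and fill it from $\mu$. Reserve a uniform position $i^*\notin I$ for the input $\varphi$. Fill the remaining positions from $\nu$, and choose the coins uniformly. The test accepts if some survivor $(i,z)$ has $i\in I$.

Hardwire the unique solutions of the entries in $I$. A pruning procedure has no auxiliary inputs, so the test only has to evaluate $D$ at $t-1$ known points. It is therefore a *deterministic* circuit of size $\mathrm{poly}(Ks)$.

- If $\varphi\sim\nu$, then $\tau\sim H_{t-1}$ and every solution has $i\in I$. The test accepts with probability $a_{t-1}$.
- If $\varphi\sim\mu$, then $\tau\sim H_t$. Given $\tau$ and the coins, $i^*$ is uniform among the $t$ satisfiable positions. A unique survivor lies at position $i^*$ with conditional probability $1/t$. So the test accepts with probability at most $a_t-p/t$.

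These differences sum to at least
$$\sum_{t=1}^K\Bigl(a_{t-1}-a_t+\frac pt\Bigr)\ge p\ln K-1\ge1 .$$
Hence some fixed test has advantage at least $1/K$. Lemma 9 gives a deterministic separator of size $\mathrm{poly}(Ks)$.

Lemma 10 preserves the number of inputs. So satisfiability has circuits of size $2^{c\eta v}\mathrm{poly}(s)$, where $c$ depends on the procedure but not on $\eta$. Take $\eta=\delta/c$. ∎

## 8. Scope

Theorem 1 settles the oracle question. It does not exclude a nonrelativizing proof that UP = NP collapses PH.

The proof of Theorem 2 relativizes. So, relative to $A$, every NP language has unique witnesses, yet no filter procedure isolates an original witness with probability $n^{-1+\varepsilon}$. In particular, UP = NP does not imply by a relativizing proof that an NP machine can single out one satisfying assignment of every satisfiable instance. This implication was also raised in [F03].

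Theorem 2 concludes NP ⊆ coNP/poly, which is weaker than the conclusion NP ⊆ P/poly obtained in the more restricted settings of [DKMW13, BD26b, BD26c]. For filter procedures our conclusion is exact, since the theorem is an equivalence. We do not determine whether pruning with success $n^{-1+\varepsilon}$ implies NP ⊆ P/poly.

Theorem 3 uses the success guarantee on circuits whose size is exponential in their number of inputs. The Valiant–Vazirani guarantee holds for such circuits as well.
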